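\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZT}{\mathbb{Z}_2}
\newcommand{\tS}{\tilde{S}}
\newcommand{\pa}{\partial}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\MH}{\mathcal{H}}
\newcommand{\MG}{\mathcal{G}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\LS}{\lesssim}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

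\begin{document}
\title{Isolated Branch Points of Special Lagrangian Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every nondegenerate homogeneous $\ZT$ harmonic function on $\R^n$ of degree greater than two arises from the blow-up of a special Lagrangian current in $\C^n$, at a point where the tangent cone is a plane with multiplicity two. We construct infinitely many such functions for every $n\geq3$. It follows that every closed connected orientable surface is the link of an isolated singularity of a special Lagrangian 3-fold. It also follows that an area-minimizing current in $\R^6$ can have a branch point of density two whose order lies strictly between $1$ and $\frac32$.
\end{abstract}
\maketitle

\section{Introduction}

Write $\C^n=\R^n_x\oplus i\R^n_y$, with $\omega=\sum dy_j\wedge dx_j$ and $\Omega=\bigwedge_j(dx_j+i\,dy_j)$. An oriented $n$-dimensional submanifold, or integral current, is special Lagrangian if it is calibrated by $\Re\Omega$. Up to orientation, this means that $\omega$ and $\Im\Omega$ vanish on it. Such currents minimize area \cite{HL}, and they are one of the few sources of singular minimizers outside complex geometry.

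The most difficult singular points of an area-minimizing current are the flat ones, where a tangent cone is a plane with multiplicity at least two. Almgren's theory \cite{Alm,DLS} analyses such a point by stretching the normal directions until a homogeneous multivalued harmonic function appears. The degree of this function is the basic invariant of the point \cite{DSk,KW}. We use an elementary version of it. A current $L$ with tangent plane $\Pi$ at the origin has \emph{order} $\kappa$ there if
$$\sup_{\operatorname{spt}L\cap B_r}\operatorname{dist}(\cdot,\Pi)\asymp r^{\kappa}\quad\text{as }r\to0.$$

The standard flat singularities in Euclidean space come from complex analytic varieties. At a point of density two, each normal coordinate solves a quadratic equation with holomorphic coefficients, so the order belongs to $\{\frac32,2,\frac52,\dots\}$. Isolated flat singularities in dimension three can be obtained from two tangent smooth special Lagrangians, or from a twisted conormal bundle \cite{HL,Bor} of a branched minimal surface. Their links are spheres. Much wilder singular sets exist for smooth ambient metrics \cite{Liu}, but there the metric is chosen to fit the current. This leaves the following question.

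\begin{question}\label{question}
Which homogeneous two-valued harmonic functions occur as blow-ups of area-minimizing currents in Euclidean space? In particular, at a flat singular point of density two, must the order be a half-integer, or at least $\frac32$? Which surfaces occur as links of isolated flat singularities in dimension three?
\end{question}

Our candidates for blow-ups are gradients of $\ZT$ harmonic functions. Let $n\geq3$, let $\Sigma\subset S^{n-1}$ be a nonempty closed submanifold of codimension two, and let $p:\tS\to S^{n-1}$ be a double covering branched along $\Sigma$. We also write $\Sigma$ for $p^{-1}(\Sigma)$. The following is the homogeneous form of the condition used in \cite{Don,He}.

\begin{definition}\label{def}
Let $f$ be a function on $\tS\setminus\Sigma$ which is odd under the deck involution and satisfies $\Delta f+\mu(\mu+n-2)f=0$, with $\mu>0$. We call $u=|x|^\mu f$ a nondegenerate homogeneous $\ZT$ harmonic function of degree $\mu$ if, in Fermi coordinates $(z_0,\eta)\in\C\times\R^{n-3}$ along $\Sigma$,
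$$f=\Re\big(B(\eta)z_0^{3/2}\big)+o(|z_0|^{3/2})$$
with $B$ nowhere zero. We say that $u$ has embedded graph if $du\neq0$ outside the cone over $\Sigma$.
\end{definition}

Set $D_c(x,y)=(e^cx,e^{(\mu-1)c}y)$. These maps preserve the two-valued graph of $\nabla u$. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $u$ be a nondegenerate homogeneous $\ZT$ harmonic function on $\R^n$ of degree $\mu>2$. There is a special Lagrangian integral current $L$, without boundary in a ball about $0\in\C^n$, such that
\begin{itemize}
\item[(i)] the unique tangent cone of $L$ at $0$ is $\R^n$ with multiplicity two;
\item[(ii)] away from $0$, $L$ is an immersed copy of $\tS\times\R$, and as $c\to-\infty$ the immersions $D_{-c}L$ converge locally in $C^1$ to the graph of $\nabla u$. In particular, $L$ has order $\mu-1$;
\item[(iii)] if $u$ has embedded graph, then $0$ is the only singular point of $L$, and $L\cap\pa B_r$ is diffeomorphic to $\tS$ for all small $r$.
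\end{itemize}
\end{theorem}

Taubes and Wu \cite{TW} found homogeneous $\ZT$ harmonic functions on $\R^3$ with the symmetries of regular polyhedra. Chen and He \cite{CH} found examples with any even number of branch rays, and rigidity is studied in \cite{CH,HHS}. To apply Theorem \ref{thm_main} we also need nondegeneracy, an embedded graph and a bound on the degree. We construct a family with all three properties.

\begin{theorem}\label{thm_examples}
For all $n\geq3$ and $m\geq3$, there is a nondegenerate homogeneous $\ZT$ harmonic function on $\R^n$, of degree $\mu>2$ and with embedded graph, for which $\tS\cong\#_{m-1}(S^1\times S^{n-2})$. When $n=m=3$, its degree satisfies $2<\mu<\frac52$.
\end{theorem}

Together these theorems show that neither restriction on the order in Question \ref{question} holds, and that the topology of the link is unbounded.

\begin{corollary}\label{cor}
\begin{itemize}
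\item[(i)] There is an area-minimizing 3-dimensional current in a ball of $\R^6$ with a single singular point, at which the tangent cone is a plane with multiplicity two, the link has genus two, and the order lies in $(1,\frac32)$.
\item[(ii)] Every closed connected orientable surface is the link of an isolated singular point of a special Lagrangian 3-fold in $\C^3$. If the genus is not one, the point can be taken flat of density two.
\item[(iii)] For every $n\geq3$, isolated flat singularities of special Lagrangian $n$-folds of density two have infinitely many topological types.
\end{itemize}
\end{corollary}

The closest earlier construction is that of Franceschini, Mazzeo and Minter \cite{FMM}, who obtain two-valued minimal graphs with new frequencies and stratified branch sets from functions of Taubes--Wu type. They graph the function itself, so the surface stays branched in codimension two, and it is constructed as a minimal surface rather than as a minimizer. We graph the gradient, which smooths out the branch cone and produces a calibrated current. Singularities with prescribed tangent cones of multiplicity one are constructed in \cite{CHS,Joy,Ye,DG}. Haskins and Kapouleas \cite{HK} constructed special Lagrangian cones over surfaces of every odd genus. Our examples are not cones, and they say nothing about the links of cones.

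The main idea comes from He \cite{He}, who deformed twice a compact special Lagrangian in the direction $t\alpha$ of a nondegenerate $\ZT$ harmonic 1-form $\alpha$. He builds approximate solutions to arbitrary order in $t$, moving the branch locus at each step. The geometry of these solutions degenerates only like a power of $t$, so a sufficiently accurate one can be corrected. We apply this scheme inside a single submanifold, in which the role of $t$ is played by the function $|x|^{\mu-2}$.

Two difficulties arise. First, the branch locus must move from one scale to the next. We show that the graph of $\nabla u$ is a smooth Lagrangian and work in a Weinstein neighborhood of this graph. The motion of the branch locus is then part of a smooth unknown function. Second, the lower bound for the first eigenvalue used in \cite{He} is of no help here. The correction must vanish to high order at the origin, and on such functions the Laplacian is indefinite. We invert it by comparison with a subelliptic limit, using a duality argument of the kind introduced by Schatz \cite{Sch}.

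Section \ref{sec_analytic} develops the analysis on the branched covering, and Section \ref{sec_equation} sets up the special Lagrangian equation. The approximate solutions are constructed in Section \ref{sec_approx} and studied in Section \ref{sec_geometry}. Theorem \ref{thm_main} is proved in Section \ref{sec_nearby}, and the remaining results in Section \ref{sec_examples}.

\textbf{Conventions.} We write $A\LS A'$ if $A\leq CA'$, and $A\asymp A'$ if both inequalities hold. Constants may depend on $u$ and on the numbers $N,K$ chosen below, but not on the point. For positive quadratic forms, $A=(1+O(\epsilon))A'$ means that $|A(\alpha,\beta)-A'(\alpha,\beta)|\LS\epsilon|\alpha|_{A'}|\beta|_{A'}$.

\section{Homogeneous Multivalued Harmonic Functions and the Analytic Theory}\label{sec_analytic}

In this section we choose a smooth structure on $\tS$ for which the Dirichlet form has smooth coefficients. We then show that the graph of $\nabla u$ is smooth. For related regularity results on branch sets, see \cite{Don,Kru}.

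\subsection{The smooth structure on the branched covering}
Let $\langle\,,\rangle$ be the complex bilinear extension of the round metric $g_S$. Suppose a complex function $z$ defines $\Sigma$ submersively. A smooth function is then divisible by $z$ if and only if its Taylor series along $\Sigma$ is. Indeed, Borel's lemma reduces this to functions vanishing to infinite order, for which it is clear.

\begin{lemma}\label{lem_coordinate}
In each Fermi chart there is a smooth function $z=z_0+O(|z_0|^2)$ such that $\langle dz,dz\rangle$ is divisible by $z$. On overlapping charts these functions agree up to complex conjugation and multiplication by a nowhere vanishing smooth function.
\end{lemma}
\begin{proof}
We look for $z=z_0-\psi$ with $\psi=\sum_{j\geq2}\psi_j(\eta)\bar z_0^j$. The condition is that the series $\langle dz,dz\rangle$ vanish after the substitution $z_0=\psi$. Along $\Sigma$ we have $\langle dz_0,dz_0\rangle=\langle dz_0,d\eta\rangle=0$ and $\langle dz_0,d\bar z_0\rangle=2$. Hence the coefficient of $\bar z_0^{j-1}$ is $-4j\psi_j$ plus an expression in $\psi_2,\dots,\psi_{j-1}$ and their derivatives. This determines $\psi$ uniquely, and Borel's lemma gives $z$.

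Let $z'$ come from another chart, conjugated if necessary. Its Taylor series is a unit times $z_0-\psi'(\bar z_0,\eta)$, with $\psi'=O(\bar z_0^2)$. Multiplication by a unit does not affect the condition, so $\psi'=\psi$. Thus $z'/z$ is smooth and nowhere zero.
\end{proof}

The charts $(\zeta,\eta)$ with $\zeta^2=z$ are therefore compatible. They make $\tS$ a closed connected oriented manifold and $p$ a smooth map. Fix a smooth metric on $\tS$, with volume form $dA$. Outside $\Sigma$, define a function $\varrho$ and a quadratic form $q$ on covectors by
$$p^*d\Vol_{g_S}=\varrho\,dA,\qquad q=\varrho\,(p^*g_S)^{-1}.$$

\begin{lemma}\label{lem_q}
Both $\varrho$ and $q$ extend smoothly to $\tS$. Near $\Sigma$,
\begin{equation}\label{eq_grushin}
\varrho\asymp|\zeta|^2,\qquad q(\alpha,\alpha)\asymp|\alpha_\zeta|^2+|\zeta|^2|\alpha_\eta|^2.
\end{equation}
\end{lemma}
\begin{proof}
The function $\varrho$ is $|\zeta|^2$ times a smooth positive function. We have
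$$\langle d\zeta,d\zeta\rangle=\frac{\langle dz,dz\rangle}{4z},\qquad
|\zeta|^2\langle d\zeta,d\bar\zeta\rangle=\tfrac14\langle dz,d\bar z\rangle,\qquad
|\zeta|^2\langle d\zeta,d\eta\rangle=\tfrac12\bar\zeta\langle dz,d\eta\rangle.$$
All three are smooth, the first by Lemma \ref{lem_coordinate}. The comparison follows from $p^*g_S\asymp|\zeta|^2|d\zeta|^2+|d\eta|^2$.
\end{proof}

\subsection{Subelliptic theory}
Put $\ML=-\dv(q\,d\,\cdot)$, where the divergence is taken with respect to $dA$. Outside $\Sigma$ this is $-\varrho\Delta$. We use the interior regularity theorem of Kohn and Nirenberg in the following form.

\begin{theorem}[\cite{KN}]\label{thm_KN}
Let $A$ be a smooth nonnegative quadratic form on the cotangent bundle of a manifold. Suppose that $\|\phi\|_{H^{1/2}}^2\LS\int A(d\phi,d\phi)+\phi^2$ for smooth $\phi$ supported in any fixed compact set. Let $Z$ be a smooth vector field with $|Z\phi|^2\LS A(d\phi,d\phi)$, and let $c$ be a smooth function. Suppose $\phi$ lies locally in the closure of the smooth functions for the above energy, and solves $\dv(A\,d\phi)+Z\phi+c\phi=h$ weakly. Then for $j\geq0$ and $U'\Subset U$,
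$$\|\phi\|_{H^{j+1}(U')}\LS\|h\|_{H^j(U)}+\|\phi\|_{L^2(U)}.$$
\end{theorem}

Let $M=\tS\times\R$, with $s$ the second coordinate, and put $q_0=q+\varrho\,\pa_s\otimes\pa_s$. The hypothesis of the theorem holds for $q$ on $\tS$ and for $q_0$ on $M$. To see this, use \eqref{eq_grushin}, take the Fourier transform in the variables other than $\zeta$, and apply the oscillator inequality $-\Delta_\zeta+|k|^2|\zeta|^2\geq2|k|$.

In particular, $\ML$ is self-adjoint on $L^2(dA)$ with compact resolvent, and $\ML+\varrho$ is positive and invertible. The Fredholm alternative gives the following.

\begin{proposition}\label{prop_spectrum}
There is a discrete set $\Lambda\subset[0,\infty)$ such that $\ML-\lambda\varrho$ is invertible for all $\lambda\in\C\setminus\Lambda$. For real $\lambda$, its kernel $K_\lambda$ is a finite dimensional space of smooth functions. The equation $(\ML-\lambda\varrho)\phi=h$ has a smooth solution whenever $h$ is smooth and $L^2(dA)$-orthogonal to $K_\lambda$.
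\end{proposition}

\subsection{The graph of the gradient}
Identify $M$ with the branched covering of $\R^n\setminus\{0\}$ by $x=e^sp$. Define
$$\iota=(x,\nabla u)=(e^sp,\;e^{(\mu-1)s}y_0),\qquad y_0=\mu fp+\nabla^{S}f.$$

\begin{proposition}\label{prop_graph}
The map $\iota:M\to\C^n$ is a smooth Lagrangian immersion, and $\iota(\cdot,s+c)=D_c\iota(\cdot,s)$. Along $\Sigma$ we have $y_0=0$ and $|dy_0|^2=b\,|d\zeta|^2$, where $b=\frac94|B|^2>0$. If $u$ has embedded graph, then $\iota$ is an embedding.
\end{proposition}
\begin{proof}
We have $f=O(|\zeta|^3)$, so interior estimates show that $f$ is Lipschitz on $\tS$. Cutting off near $\Sigma$ shows that $\ML f=\mu(\mu+n-2)\varrho f$ holds weakly on all of $\tS$. By Theorem \ref{thm_KN}, $f$ is smooth, and so $f=\Re(B\zeta^3)+O(|\zeta|^4)$.

We claim that $\pa_zf=\pa_\zeta f/(2\zeta)$ is smooth. Write the Taylor series of $f$ as $\sum_j\zeta^jf_j(\bar\zeta,\eta)$. The terms of $\Delta$ containing $\pa_z$ are
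$$\langle dz,dz\rangle\pa_z^2+2\langle dz,d\bar z\rangle\pa_z\pa_{\bar z}+2\langle dz,d\eta\rangle\pa_z\pa_\eta+(\Delta z)\pa_z.$$
The coefficients are series in $\zeta^2$ and $\bar\zeta^2$, and the first is divisible by $\zeta^2$. The coefficient of $\zeta^{-1}$ in the equation for $f$ therefore involves only $f_1$. It gives
$$\pa_{\bar\zeta}f_1=\bar\zeta\,\mathcal Df_1,$$
where $\mathcal D$ is a first order operator in $\eta$ whose coefficients are power series in $\bar\zeta$. Since $f_1(0,\eta)=0$, induction gives $f_1=0$. Hence $\pa_\zeta f$ is divisible by $\zeta$, which proves the claim.

It follows that $y_0$ is smooth, with $y_0=\Re(\frac32B\zeta\,\nabla z)+O(|\zeta|^2)$. Along $\Sigma$ the real and imaginary parts of $\nabla z$ are orthonormal, which gives the formula for $|dy_0|^2$. The kernel of $dx$ along $\Sigma\times\R$ is the $\zeta$-plane, so $\iota$ is an immersion. It is Lagrangian because it is a gradient graph on a dense set. Finally, two distinct points with the same $x$ have opposite values of $\nabla u$, which proves the last statement.
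\end{proof}

\section{The Special Lagrangian Equation near the Graph}\label{sec_equation}

In this section we write the special Lagrangian condition as a scalar equation on the cylinder $M$. From now on $\mu>2$, and
$$\delta=\mu-2,\qquad t=e^{\delta s}.$$
Norms on $M$ are taken in the product metric, and integrals and divergences with respect to $dA\,ds$.

\subsection{An equivariant Weinstein neighborhood}
The maps $D_c$ multiply $\omega$ by $e^{\mu c}$. Let $\R$ act on $T^*M$ by translation by $c$, followed by multiplication by $e^{\mu c}$ in the fibers. Let $\lambda_M$ be the tautological 1-form.

\begin{lemma}\label{lem_weinstein}
There is an equivariant smooth map $\Psi$, from an invariant neighborhood of the zero section of $T^*M$ to $\C^n$, which extends $\iota$ and satisfies $\Psi^*\omega=d\lambda_M$.
\end{lemma}
\begin{proof}
Choose a Lagrangian complement $E$ of $d\iota(TM)$ along $\tS\times\{0\}$, and extend it to $M$ using $D_c$. On the total space of $E$, put $\Psi_0=\iota+W$, where $W$ is the fiber variable. Then
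$$\Psi_0^*\omega=d\beta,\qquad\beta=\omega(W,d\iota)+\tfrac12\omega(W,dW).$$
The fibers of $E$ are Lagrangian, so $\beta$ vanishes on vertical vectors. Hence $\beta=\Theta^*\lambda_M$ for a fiber-preserving map $\Theta:E\to T^*M$. This map is equivariant, and its fiber derivative at the zero section is the isomorphism $W\mapsto\omega(W,d\iota)$. Since $\tS$ is compact, $\Theta$ is invertible on an invariant neighborhood of the zero section. Take $\Psi=\Psi_0\circ\Theta^{-1}$.
\end{proof}

For a function $v$ on $M$ which is small in $C^2$, we define the Lagrangian immersion
$$F_v=\Psi\circ d(e^{\mu s}v)=(e^s\hat x,\;e^{(\mu-1)s}\hat y).$$
By equivariance, $(\hat x,\hat y)$ is a smooth function of $v$, $dv$ and the point of $\tS$, with no explicit dependence on $s$. It equals $(p,y_0)$ when $v=0$. If $V$ is the variation of $F_v$ in the direction $\dot v$, then
\begin{equation}\label{eq_hamiltonian}
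\omega(V,dF_v)=d(e^{\mu s}\dot v).
\end{equation}

\subsection{The structure of the equation}
Define $\SL(v)$ by $F_v^*\Im\Omega=e^{(n+\delta)s}\,\SL(v)\,dA\,ds$.

\begin{proposition}\label{prop_structure}
We have
$$\SL(v)=\sum_{0\leq j<n/2}(-1)^jt^{2j}E_j(v),$$
where each $E_j$ is a smooth function of the 2-jet of $v$, invariant under translation in $s$. Moreover $E_0(0)=0$, and the linearization of $E_0$ at $0$ is
$$P=\varrho\,(\pa_s+\mu)(\pa_s+\mu+n-2)-\ML.$$
\end{proposition}
\begin{proof}
Write $\Omega=\sum i^j\Omega_j$, where $\Omega_j$ has degree $j$ in $dy$. Then $D_c^*\Omega_j=e^{(n+j\delta)c}\Omega_j$, which gives the first statement.

On the graph of the gradient of a function $w$, the form $\Omega_1$ equals $\Delta w\,dx_1\wedge\dots\wedge dx_n$. This shows that $E_0(0)=0$. Outside $\Sigma\times\R$, the immersion $F_{\epsilon v}$ is locally such a graph. By \eqref{eq_hamiltonian}, its potential is $u+\epsilon e^{\mu s}v+O(\epsilon^2)$, up to a constant. So the derivative of $F_{\epsilon v}^*\Omega_1$ at $\epsilon=0$ is $\Delta(e^{\mu s}v)\,e^{ns}\varrho\,dA\,ds$. In polar coordinates this is the stated formula, which extends over $\Sigma\times\R$ by continuity.
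\end{proof}

\section{Construction of the Approximate Solutions}\label{sec_approx}

In this section we solve $\SL(v)=0$ to arbitrary order as $s\to-\infty$. Let $\mathcal P$ be the space of polynomials in $s$ with coefficients in $C^\infty(\tS)$. We write $h=O_\infty(t^j)$ if $h$ and each of its derivatives are $O(t^j)$ as $s\to-\infty$.

\begin{theorem}\label{thm_approx}
For every $K\geq1$ there is a function $v_K=\sum_{j=1}^Kt^{2j}w_j$, with $w_j\in\mathcal P$, such that $\SL(v_K)=O_\infty(t^{2K+1})$. In particular, $v_K=O_\infty(t^{3/2})$.
\end{theorem}

The inductive step uses the following lemma.

\begin{lemma}\label{lem_formal}
For $\gamma>0$, the operator $P$ maps $e^{\gamma s}\mathcal P$ onto itself.
\end{lemma}
\begin{proof}
Put $\lambda=(\gamma+\mu)(\gamma+\mu+n-2)$ and $c=2\gamma+2\mu+n-2>0$. Then
$$e^{-\gamma s}Pe^{\gamma s}=(\lambda\varrho-\ML)+c\varrho\,\pa_s+\varrho\,\pa_s^2.$$
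The form $\int\varrho\phi\phi'\,dA$ is positive definite on $K_\lambda$. By Proposition \ref{prop_spectrum}, every $h\in C^\infty(\tS)$ can therefore be written as $h=(\lambda\varrho-\ML)w+\varrho\phi$, with $w$ smooth and $\phi\in K_\lambda$. The operator above sends
$$s^jw+\frac{s^{j+1}\phi}{c(j+1)}$$
to $s^jh$ plus terms of lower degree in $s$. We conclude by induction on the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_approx}]
Start with $v_0=0$. By Proposition \ref{prop_structure} and Taylor's theorem, $\SL(v_K)$ has an asymptotic expansion with terms in $t^{2j}\mathcal P$, $j\geq1$. If $\SL(v_K)=O_\infty(t^{2K+1})$, then
$$\SL(v_K)=t^{2K+2}h+O_\infty(t^{2K+3})\quad\text{with }h\in\mathcal P.$$
Adding $t^{2K+2}w$ to $v_K$ changes $\SL(v_K)$ by $P(t^{2K+2}w)+O_\infty(t^{2K+3})$. By Lemma \ref{lem_formal}, we can choose $w\in\mathcal P$ to cancel the leading term.
\end{proof}

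\begin{remark}
The functions $w_j$ will in general contain a term $\Re(A\zeta)=\Re(Az^{1/2})$. Since $\iota$ is an immersion, such a term is realized by a smooth horizontal displacement of size comparable to $|A/B|$. This is the motion of the branch locus in \cite{Don,He}.
\end{remark}

\section{The Geometry of the Approximate Solutions}\label{sec_geometry}

In this section we study the metric induced by $F_{v_K}$ and invert its Laplacian on rapidly decaying functions. The essential point is that the loss in our estimates is a power of $t$ which depends only on $n$.

\subsection{The induced metric}
For $s\ll0$, write the induced metric as $g=e^{2s}G$, and set $q_t=\sqrt{\det G}\;G^{-1}$. The same recipe applied to $G_0=ds^2+p^*g_S$ gives $q_0$. For a covector $\alpha$, put $|\alpha|_t^2=q_0(\alpha,\alpha)+t^2|\alpha|^2$.

\begin{proposition}\label{prop_metric}
For $s\ll0$, the tensor $G$ and all its derivatives are bounded, and $G(X,X)\gtrsim t^2|X|^2$. Moreover,
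\begin{equation}\label{eq_compare}
q_t(\alpha,\alpha)\asymp|\alpha|_t^2,\qquad|q_t(\alpha,\beta)-q_0(\alpha,\beta)|\LS t^{1/2}|\alpha|_t|\beta|.
\end{equation}
\end{proposition}
\begin{proof}
We have
$$e^{-s}dF_{v_K}=\big(d\hat x+\hat x\,ds,\;t(d\hat y+(\mu-1)\hat y\,ds)\big),$$
so $G$ and its derivatives are bounded. With $0$ in place of $v_K$, this map sends $X$ to a vector of length $\gtrsim t|X|$, because $\iota$ is an immersion. Passing from $0$ to $v_K$ changes the map by $O(t^{3/2})$. Therefore
$$G=(1+O(t^{1/2}))(G_0+t^2G_1),\qquad G_1=|dy_0+(\mu-1)y_0\,ds|^2,$$
and the lower bound on $G$ follows.

Outside the region $|\zeta|\leq t^{1/2}$ we have $G_0\gtrsim t|\cdot|^2$. There $G=(1+O(t^{1/2}))G_0$, and \eqref{eq_compare} follows.

Inside this region, let $k=g_\Sigma+ds^2$. Proposition \ref{prop_graph} gives $G_1=b|d\zeta|^2+O(|\zeta|)$, so
$$G_0=(1+O(t))\big(4|\zeta|^2|d\zeta|^2+k\big),\qquad
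G=(1+O(t^{1/2}))\big((4|\zeta|^2+t^2b)|d\zeta|^2+k\big).$$
The quadratic form associated with a metric $\ell|d\zeta|^2+k$ is $|\alpha_\zeta|^2+\ell\,|\alpha_{\eta,s}|_k^2$, times a smooth positive factor independent of $\ell$. This gives the first part of \eqref{eq_compare}. For the two values of $\ell$ above, the associated bilinear forms differ by $O(t^2|\alpha||\beta|)=O(t|\alpha|_t|\beta|)$. This gives the second part.
\end{proof}

We normalize the Laplacian of $g$ as follows:
\begin{equation}\label{eq_Pt}
\begin{split}
P_tv&=e^{-(n+\delta)s}\dv\big(e^{(n-2)s}q_t\,d(e^{\mu s}v)\big),\\
\Delta_g(e^{\mu s}v)\,d\Vol_g&=e^{(n+\delta)s}\,P_tv\;dA\,ds.
\end{split}
\end{equation}

\subsection{The weighted estimate}
For $N>0$, put $\nu=\mu+N\delta$ and $\nu'=\nu+n-2$. We call $N$ \emph{admissible} if $\nu\nu'\notin\Lambda$. This excludes only a discrete set of values.

Fix $s_0\ll0$. We extend $q_t$ and $|\cdot|_t$ to all of $M$ by freezing them at $s_0$ for $s\geq s_0$. Then \eqref{eq_compare} holds everywhere, with $\epsilon=t(s_0)^{1/2}$ in place of $t^{1/2}$. Let $\MH$ be the completion of $C_c^\infty(M)$ in the norm $\|V\|_{\MH}^2=\int|dV|_t^2+V^2$. The inclusion $H^1(M)\subset\MH$ is bounded. Define
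$$\MB(V,\Phi)=\int q_t(dV+\nu V\,ds,\;d\Phi-\nu'\Phi\,ds),$$
and define $\MB_0$ in the same way using $q_0$. For $\Phi$ compactly supported in $s<s_0$, integration by parts gives
\begin{equation}\label{eq_weak}
\MB(V,\Phi)=-\int t^{-N}P_t(t^NV)\,\Phi.
\end{equation}

\begin{lemma}\label{lem_limit}
Let $N$ be admissible. For every $h\in L^2(M)$ there is $\Phi\in H^1(M)$ such that $\MB_0(V,\Phi)=\int Vh$ for all $V\in C_c^\infty(M)$, and $\|\Phi\|_{H^1}\LS\|h\|_{L^2}$. The same holds with the two arguments of $\MB_0$ exchanged.
\end{lemma}
\begin{proof}
After the Fourier transform in $s$, the two equations become
$$(\ML-\lambda_k\varrho)\hat\Phi=\hat h,\qquad\lambda_k=(\nu\mp ik)(\nu'\mp ik).$$
The number $\lambda_k$ is real only for $k=0$, so it never lies in $\Lambda$. For large $|k|$ we have $-\Re\lambda_k\geq1+k^2/2$. Using the positivity of $\ML+\varrho$ for large $|k|$, and Proposition \ref{prop_spectrum} for bounded $k$, we obtain
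$$\int_{\tS}q(d\hat\Phi,d\overline{\hat\Phi})+k^2\varrho|\hat\Phi|^2+|\hat\Phi|^2\LS\int_{\tS}|\hat h|^2$$
uniformly in $k$. By Plancherel's theorem, there is a solution $\Phi$ of finite $q_0$-energy with $\|\Phi\|_{L^2}\LS\|h\|_{L^2}$. The first order term of the equation is a constant multiple of $\varrho\,\pa_s$, so Theorem \ref{thm_KN} applies on $M$. Summing its estimate, with $j=0$, over unit translates in $s$ gives the $H^1$ bound.
\end{proof}

\begin{theorem}\label{thm_inverse}
Let $N$ be admissible. If $s_0$ is sufficiently negative, then $V\mapsto\MB(V,\cdot)$ is an isomorphism from $\MH$ to $\MH^*$.
\end{theorem}
\begin{proof}
All constants in this proof are independent of $s_0$. Let $V\in C_c^\infty(M)$, and let $\Xi$ be the norm of $\MB(V,\cdot)$ in $\MH^*$. The first part of \eqref{eq_compare} gives G\aa rding's inequality $\|V\|_{\MH}^2\LS\MB(V,V)+\|V\|_{L^2}^2$. Hence
\begin{equation}\label{eq_garding}
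\|V\|_{\MH}\LS\Xi+\|V\|_{L^2}.
\end{equation}
Take $\Phi$ from Lemma \ref{lem_limit} with $h=V$. By the second part of \eqref{eq_compare},
$$\|V\|_{L^2}^2=\MB_0(V,\Phi)\leq\MB(V,\Phi)+C\epsilon\|V\|_{\MH}\|\Phi\|_{H^1}\LS\big(\Xi+\epsilon\|V\|_{\MH}\big)\|V\|_{L^2}.$$
For small $\epsilon$, this and \eqref{eq_garding} give $\|V\|_{\MH}\LS\Xi$. By density the estimate holds on $\MH$, so the map is injective with closed range. The same argument applies to the transposed form, so the range is all of $\MH^*$.
\end{proof}

\subsection{Schauder estimate and the linearized operator}
For $s_1\leq s_0-1$, let $X^j_N$ be the Banach space of functions on $\tS\times(-\infty,s_1]$ with norm
$$\|v\|_{X^j_N}=\sup_{s\leq s_1}t(s)^{-N}\|v\|_{C^{j,1/2}(\tS\times[s-1,s])}.$$

\begin{proposition}\label{prop_schauder}
There is a number $\kappa>0$, depending only on $n$, with the following properties. Let $K\geq1$, let $N$ be admissible, and let $s_0$ be sufficiently negative.
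\begin{itemize}
\item[(i)] $P_t$ has a linear right inverse $\MG:X^0_{N+1}\to X^2_{N-\kappa}$, bounded independently of $s_1$.
\item[(ii)] The linearization of $\SL$ at $v_K$ is $P_t+R$, where on each strip $\tS\times[s-1,s]$,
$$\|Rv\|_{C^{0,1/2}}\LS t^{2K-\kappa}\|v\|_{C^{2,1/2}}.$$
\end{itemize}
\end{proposition}
\begin{proof}
By Proposition \ref{prop_metric}, the $C^3$ norms of $G^{-1}$, $(\det G)^{\pm1/2}$ and $q_t$ on a strip are $\LS t^{-\kappa_0}$, where $\kappa_0$ depends only on $n$. Also $q_t\gtrsim t^2|\cdot|^2$.

For (i), work near a given point and make a linear change of coordinates turning $q_t$ into the identity there. On a ball of radius $t^{\kappa_1}$, with $\kappa_1=\kappa_1(n)$ large, the rescaled operator is uniformly elliptic with bounded $C^1$ coefficients. Apply the interior Schauder estimate on each such ball and scale back. This gives
\begin{equation}\label{eq_schauder}
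\|v\|_{C^{2,1/2}(\tS\times[s-1,s])}\LS t^{-\kappa}\big(\|P_tv\|_{C^{0,1/2}(U_s)}+\|v\|_{L^2(U_s)}\big),
\end{equation}
where $U_s=\tS\times[s-2,s+1]$ and $\kappa=\kappa(n)$.

Given $h\in X^0_{N+1}$, extend it by even reflection across $s_1$ and cut it off before $s_1+1$. Since $t$ decays exponentially as $s\to-\infty$, we have $\|t^{-N}h\|_{L^2}\LS\|h\|_{X^0_{N+1}}$. By Theorem \ref{thm_inverse}, there is a unique $V\in\MH$ with $\MB(V,\Phi)=-\int t^{-N}h\Phi$ for all $\Phi\in\MH$, and $\|V\|_{L^2}\LS\|h\|_{X^0_{N+1}}$. Put $\MG h=t^NV$. By \eqref{eq_weak}, $P_t\MG h=h$ on $s<s_0$. The bound now follows from \eqref{eq_schauder}.

For (ii), write $F_{v_K}^*\Omega=e^{i\theta}d\Vol_g$. Then
$$\sin\theta=t\,\SL(v_K)(\det G)^{-1/2}.$$
The cylinder is connected, and away from $\Sigma$ the tangent planes approach $\R^n$ with its positive orientation. So $\cos\theta>0$. Hence $\sin\theta$ and $1-\cos\theta$ are $O(t^{2K-\kappa_2})$ in $C^2$, with $\kappa_2=\kappa_2(n)$.

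Let $V$ be the variation of $F_{v_K}$ in the direction $v$, and let $\phi=e^{\mu s}v$. By \eqref{eq_hamiltonian}, $V=V^\top+i\nabla\phi$, with $V^\top$ tangential. Cartan's formula shows that the variation of $F_{v_K}^*\Im\Omega$ is
$$d\big(\cos\theta\;\nabla\phi\lrcorner\,d\Vol_g+\sin\theta\;V^\top\lrcorner\,d\Vol_g\big).$$
As a vector field on $M$, $V^\top$ is $G^{-1}$ applied to a linear expression in $v$ and $dv$ whose coefficients and their derivatives are bounded. Comparing with \eqref{eq_Pt}, every term of $R$ contains $\sin\theta$, $1-\cos\theta$ or one of their first derivatives. The other factors are bounded by fixed powers of $t^{-1}$. This proves (ii), after enlarging $\kappa$.
\end{proof}

\section{The Nearby Special Lagrangian and the Proof of the Main Theorem}\label{sec_nearby}

In this section we correct the approximate solution and describe the resulting singularity. We choose an admissible $N\geq2\kappa+2$, then $K$ with $2K\geq N+1$, and then $s_0$ as in Proposition \ref{prop_schauder}.

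\begin{proposition}\label{prop_solution}
If $s_1$ is sufficiently negative, there is $w\in X^2_{N-\kappa}$ with $\SL(v_K+w)=0$.
\end{proposition}
\begin{proof}
Write $\SL(v_K+w)=\SL(v_K)+P_tw+Rw+Q(w)$. By Proposition \ref{prop_structure}, on each strip and for small $w,w'$,
$$\|Q(w)-Q(w')\|_{C^{0,1/2}}\LS\big(\|w\|_{C^{2,1/2}}+\|w'\|_{C^{2,1/2}}\big)\|w-w'\|_{C^{2,1/2}}.$$
On the unit ball of $X^0_{N+1}$, consider
$$T(h)=-\SL(v_K)-R\MG h-Q(\MG h).$$
Put $t_1=t(s_1)$. By Theorem \ref{thm_approx}, the first term has norm $\LS t_1^{2K-N}$. By Proposition \ref{prop_schauder}, the other two terms vanish at $h=0$ and have Lipschitz constants $\LS t_1^{2K-2\kappa-1}$ and $\LS t_1^{N-2\kappa-1}$. All three exponents are at least one, and the constants do not depend on $s_1$. For small $t_1$, the map $T$ is therefore a contraction of the unit ball. If $h$ is its fixed point, take $w=\MG h$.
\end{proof}

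\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $F=F_{v_K+w}$. Since $N-\kappa\geq2$, the function $v_K+w$ is $O(t^{3/2})$ in $C^2$. Hence
\begin{equation}\label{eq_limit}
D_{-c}F(\cdot,\cdot+c)\to\iota\quad\text{in }C^1_{\mathrm{loc}}(M)\text{ as }c\to-\infty.
\end{equation}
After decreasing $s_1$, the map $F$ is a $C^{1,1/2}$ Lagrangian immersion with $F^*\Im\Omega=0$. Its domain is connected and $F^*\Re\Omega>0$ away from $\Sigma$, so it is calibrated by $\Re\Omega$. Its local sheets are real analytic by Morrey's theorem \cite{Mor,HL}.

We have $|F|\asymp e^s$ and $|dF|\LS e^s$. So the part $s\leq c$ has volume $O(e^{nc})$, and its boundary has volume $O(e^{(n-1)c})$. It follows that $L=F_*[\tS\times(-\infty,s_1]]$ is a special Lagrangian integral current with no boundary near $0$.

Since $\mu>2$, \eqref{eq_limit} implies that $e^{-c}F(\cdot,\cdot+c)\to(e^sp,0)$ in $C^1_{\mathrm{loc}}$. The map $p$ has degree two, and the volume bound prevents concentration at $0$. This proves (i). Statement (ii) is \eqref{eq_limit}, together with the fact that $y_0$ is not identically zero.

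Suppose now that $\iota$ is an embedding. Two points with the same image under $F$ have $s$-coordinates a bounded distance apart. Embeddings of a compact strip form an open set in $C^1$, so \eqref{eq_limit} shows that $F$ is an embedding once $s_1$ is sufficiently negative. Thus $L$ is smooth with multiplicity one away from $0$. Its density at $0$ is two, so $0$ is singular. Finally, $\pa_s|F|>0$ for $s\ll0$. The preimage of each small sphere is therefore a graph over $\tS$, which proves (iii).
\end{proof}

\section{Examples and Applications}\label{sec_examples}

In this section we prove Theorem \ref{thm_examples} and Corollary \ref{cor}. We use symmetry to reduce to a mixed Dirichlet--Neumann problem with a moving junction, as in the study of spectral minimal partitions \cite{BHV}. We locate the junction by comparing this problem with the one solved by an angular derivative. Rotational derivatives of $\ZT$ eigenfunctions are also used in \cite{CH}.

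\subsection{Two mixed boundary problems}
Write points of $S^{n-1}\subset\C\times\R^{n-2}$ as $(e^{i\varphi}\cos\vt,\;\varpi\sin\vt)$, with $0\leq\vt\leq\frac\pi2$ and $\varpi\in S^{n-3}$. All functions will be $O(n-2)$-invariant, so they depend only on $(\vt,\varphi)$. Fix $m\geq3$ and let $W=\{0<\varphi<\pi/m\}$. For $a\in[0,\frac\pi2]$, divide $\pa W$ into
$$\Gamma_a^-=\{\varphi=0,\ \vt<a\},\qquad\Gamma_a^+=\{\varphi=0,\ \vt>a\},\qquad\Gamma'=\{\varphi=\pi/m\}.$$
We consider two eigenvalue problems for the spherical Laplacian on invariant functions on $W$:
\begin{itemize}
\item[$(\mathrm P_a)$] Dirichlet on $\Gamma_a^-$ and Neumann on $\Gamma_a^+\cup\Gamma'$;
\item[$(\mathrm P_a^*)$] Neumann on $\Gamma_a^-$ and Dirichlet on $\Gamma_a^+\cup\Gamma'$.
\end{itemize}
Let $\lambda_2(a)$ be the second eigenvalue of $(\mathrm P_a)$, and let $\lambda^*(a)$ be the first eigenvalue of $(\mathrm P^*_a)$. The former is nondecreasing in $a$, and the latter is nonincreasing.

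Both are continuous on $[0,\frac\pi2]$. For interior values, nearby problems are related by diffeomorphisms close to the identity. At an endpoint, the varying Dirichlet set either increases to a whole face or decreases to a set of zero capacity.

\begin{lemma}\label{lem_crossing}
There is $a\in(0,\frac\pi2)$ with $\lambda_2(a)=\lambda^*(a)>2n$.
\end{lemma}
\begin{proof}
The eigenfunctions of $(\mathrm P_0)$ are the spherical harmonics invariant under $O(n-2)$ and the dihedral group of order $2m$. Since $m\geq3$, the second one is unique up to scale, has degree two and is independent of $\varphi$. So $\lambda_2(0)=2n$. The first eigenfunction of $(\mathrm P_0^*)$ is $\cos^m\vt\,\sin m\varphi$, so $\lambda^*(0)=m(m+n-2)>2n$.

For $a=\frac\pi2$, the reflection $\varphi\mapsto\pi/m-\varphi$ exchanges the two problems. The first eigenvalue is simple, so $\lambda^*(\frac\pi2)<\lambda_2(\frac\pi2)$. The two curves therefore cross at an interior value $a$.

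Suppose $\lambda_2(a)=2n$. A nonzero combination of the first two eigenfunctions of $(\mathrm P_a)$ has mean zero and Rayleigh quotient at most $2n$. It must be the harmonic of degree two above, but that function does not vanish on $\Gamma_a^-$. Hence $\lambda_2(a)>2n$.
\end{proof}

Fix this $a$, and write the common eigenvalue as $\lambda=\mu(\mu+n-2)$, so that $\mu>2$. Let $f$ be an eigenfunction of $(\mathrm P_a)$ with eigenvalue $\lambda$. Let $f^*$ be the positive first eigenfunction of $(\mathrm P_a^*)$. By reflection, both are smooth on $\overline W$ except at the junction $\{\varphi=0,\vt=a\}$.

Near the junction we use the Mercator coordinate $z=\int_a^\vt\frac{d\vt'}{\cos\vt'}+i\varphi$, and put $\zeta=\sqrt z$. Then $W$ becomes the first quadrant, with $\Gamma_a^+$ on the real axis and $\Gamma_a^-$ on the imaginary axis.

\begin{proposition}\label{prop_nondegenerate}
After multiplying $f$ by a constant, $\pa_\varphi f=f^*$. Moreover, $f=B\Re z^{3/2}+O(|z|^{5/2})$ with $B\neq0$.
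\end{proposition}
\begin{proof}
With $\chi=\sin^{n-3}\vt$, the eigenvalue equation becomes
$$\dv_\zeta(\chi\nabla_\zeta f)+4\lambda|\zeta|^2\chi\cos^2\vt\;f=0.$$
The coefficients are smooth and even under reflection in both axes. By reflection and elliptic regularity, $f$ and $f^*$ extend smoothly to a disc in the $\zeta$-plane. Their parities give
$$f=A\Re\zeta+O(|\zeta|^3),\qquad f^*=A^*\Im\zeta+O(|\zeta|^3).$$
Since $f^*$ is positive on the upper half disc, the Hopf lemma gives $A^*>0$.

The function $h=\pa_\varphi f$ solves the same eigenvalue equation. It vanishes on $\Gamma_a^+\cup\Gamma'$. It satisfies the Neumann condition on $\Gamma_a^-$, because $f$ extends oddly across that face. Near the junction,
$$h=\tfrac12A|\zeta|^{-2}\Im\zeta+O(|\zeta|),$$
and this expansion can be differentiated. Apply Green's formula to $h$ and $f^*$ on $W\setminus\{|\zeta|<r\}$. The interior terms cancel because the eigenvalues agree, and the terms on the faces vanish. Hence
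$$0=\lim_{r\to0}\int_{|\zeta|=r}\chi\,(f^*\pa_rh-h\,\pa_rf^*)=-\frac\pi4\chi(a)AA^*,$$
where the integral is over the quarter circle. So $A=0$.

The cubic Taylor polynomial of $f$ is now harmonic. By parity, $f=B\Re\zeta^3+O(|\zeta|^5)$, and therefore $h=-\frac32B\Im\zeta+O(|\zeta|^3)$. In particular $h$ has finite energy, so it is a multiple of the first eigenfunction $f^*$. If $h=0$, then $f$ vanishes on $\{\vt<a\}$, which contradicts unique continuation. We may thus normalize $h=f^*$, and then $B=-\frac23A^*\neq0$.
\end{proof}

\begin{proposition}\label{prop_embedded}
Outside the junction, $f$ and $df$ have no common zero in $\overline W$.
\end{proposition}
\begin{proof}
On $W\cup\Gamma_a^-$ we have $\pa_\varphi f=f^*>0$, by the strong maximum principle and the Hopf lemma. It follows that $f>0$ when $\vt\leq a$ and $\varphi>0$. It remains to consider the edge $\vt=\frac\pi2$ and the two faces with $a<\vt<\frac\pi2$.

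For $\vt>a$ both faces carry the Neumann condition. So the average $\bar f(\vt)$ of $f$ over $\varphi$ solves the eigenvalue equation there, and is regular at $\frac\pi2$. A regular solution of this ordinary differential equation is determined by its value at $\frac\pi2$. Since $\bar f(a)>0$, that value is not zero. Hence $f\neq0$ on the edge.

Suppose that $f=0$ and $df=0$ at $(\vt_1,0)$, with $a<\vt_1<\frac\pi2$. The Hopf lemma gives $\pa_\varphi^2f=\pa_\varphi f^*>0$ at this point, and the equation then gives $\pa_\vt^2f<0$. So $f$ takes negative values on both sides of $\{\vt=\vt_1\}$. On the other hand, $f(\vt_1,\varphi)>0$ for $\varphi>0$. Thus $f$ has at least three nodal domains in the $(\vt,\varphi)$ domain. This contrad Courant's theorem, since $f$ is a second eigenfunction. The same argument, with signs reversed, applies on $\Gamma'$.
\end{proof}

\subsection{Proofs of the remaining results}
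\begin{proof}[Proof of Theorem \ref{thm_examples}]
Extend $f$ to $S^{n-1}$ by even reflections in the faces of $W$. It vanishes on the $m$ disjoint discs $\{\varphi=2\pi j/m,\ \vt\leq a\}$. Let $\Sigma$ be the union of their boundaries. Cut two copies of the sphere along the discs and glue them crosswise to obtain $\tS$. This manifold is the double of a sphere with $m$ balls removed, so $\tS\cong\#_{m-1}(S^1\times S^{n-2})$.

Put $f$ on one copy and $-f$ on the other. Across each disc this is odd reflection, so we obtain an odd eigenfunction on $\tS\setminus\Sigma$. The Mercator coordinate agrees to first order with a multiple of the Fermi coordinate. By Propositions \ref{prop_nondegenerate} and \ref{prop_embedded}, $u=|x|^\mu f$ is nondegenerate and has embedded graph. We have already seen that $\mu>2$.

Now let $n=m=3$. We must show that $\lambda<\frac{35}4$. Separated solutions $(\cos\vt)^{-1/2}H(\vt)e^{ik\varphi}$ with eigenvalue $\frac{35}4$ satisfy
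$$H''+\big(9-(k^2-\tfrac14)\sec^2\vt\big)H=0.$$

For $k=\frac32$, the coefficient is at least $5$ on $[0,\frac\pi4]$. By Sturm comparison, the even solution has its first zero at some $\vt\leq\pi/(2\sqrt5)<0.71$.

For $k=0$, put $\beta=\frac\pi2-\vt$. The coefficient exceeds $9+1/(4\beta^2)$. Comparison with $\sqrt\beta\,J_0(3\beta)$ shows that the solution regular at $\beta=0$ has its first zero at some $\beta<2.41/3<0.81$, that is, at $\vt>0.76$.

These inequalities are strict, so they persist for some eigenvalue $\lambda'<\frac{35}4$. Truncate the corresponding solutions at their first zeros, and call the resulting functions of $\vt$ (including the factor $(\cos\vt)^{-1/2}$) $h_1$ and $h_2$. They are supported in $\vt<\frac34$ and $\vt>\frac34$ respectively. Then $h_1\sin\frac{3\varphi}2$ and $h_2$ are disjointly supported test functions for $(\mathrm P_{3/4})$, and $h_1\cos\frac{3\varphi}2$ is a test function for $(\mathrm P_{3/4}^*)$. Each has Rayleigh quotient $\lambda'$. Since $\lambda_2$ is nondecreasing and $\lambda^*$ is nonincreasing,
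$$\lambda\leq\max\big\{\lambda_2(\tfrac34),\,\lambda^*(\tfrac34)\big\}\leq\lambda'<\tfrac{35}4.$$
Hence $\mu<\frac52$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm_main} to the functions of Theorem \ref{thm_examples}. The case $n=m=3$ gives (i), and varying $m$ gives (iii). For $n=3$ the link has genus $m-1$, which gives (ii) for every genus at least two. Genus one is realized by the Harvey--Lawson cone over a torus \cite{HL}.

For genus zero, take $u=x_3\Re z^{3/2}+\Im z^{5/2}$ with $z=x_1+ix_2$. This function is nondegenerate of degree $\frac52$, and it has two branch rays, so $\tS=S^2$. If $z\neq0$ and $\pa_zu=0$, then $z=-\frac35ix_3$ is purely imaginary. In that case $\pa_{x_3}u=\Re z^{3/2}\neq0$. So $u$ has embedded graph, and Theorem \ref{thm_main} applies.
\end{proof}

\begin{remark}
Theorem \ref{thm_main} is local, and we do not claim that these singularities occur on compact special Lagrangians. It does not treat degenerate functions, or two-valued harmonic functions which are not gradients. We also do not know whether the orders obtained from Theorem \ref{thm_examples} are irrational.
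\end{remark}

\begin{thebibliography}{99}
\bibitem{Alm} F.~J. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem{BHV} V.~Bonnaillie-No\"el, B.~Helffer and G.~Vial, \emph{Numerical simulations for nodal domains and spectral minimal partitions}, ESAIM Control Optim. Calc. Var. 16 (2010).
\bibitem{Bor} A.~A. Borisenko, \emph{Ruled special Lagrangian surfaces}, in Minimal surfaces, Adv. Soviet Math. 15, 1993.
\bibitem{CHS} L.~Caffarelli, R.~Hardt and L.~Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. 48 (1984).
\bibitem{CH} J.~Chen and S.~He, \emph{On the existence and rigidity of critical $\ZT$ eigenvalues}, arXiv:2404.05387.
\bibitem{DSk} C.~De Lellis and A.~Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents I: the singularity degree of flat singular points}, preprint, 2023.
\bibitem{DLS} C.~De Lellis and E.~Spadaro, \emph{Regularity of area minimizing currents III: blow-up}, Ann. of Math. 183 (2016).
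\bibitem{DG} B.~Dimler and F.~Gaia, \emph{Special Lagrangians with multiple isolated singularities}, arXiv:2607.26302.
\bibitem{Don} S.~Donaldson, \emph{Deformations of multivalued harmonic functions}, Q. J. Math. 72 (2021), 199--235.
\bibitem{FMM} F.~Franceschini, R.~Mazzeo and P.~Minter, \emph{Minimal surfaces with stratified branching sets}, arXiv:2603.27168.
\bibitem{HL} R.~Harvey and H.~B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.
\bibitem{HK} M.~Haskins and N.~Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. 167 (2007).
\bibitem{HHS} A.~Haydys, S.~He and W.~A. Salm, \emph{Deformation rigidity for $\mathbb Z/2$ eigensections}, arXiv:2604.17044.
\bibitem{He} S.~He, \emph{The branched deformations of the special Lagrangian submanifolds}, Geom. Funct. Anal. 33 (2023), 1266--1321.
\bibitem{Joy} D.~Joyce, \emph{$U(1)$-invariant special Lagrangian 3-folds. III. Properties of singular solutions}, Adv. Math. 192 (2005).
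\bibitem{KN} J.~J. Kohn and L.~Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. 18 (1965), 443--492.
\bibitem{Kru} B.~Krummel, \emph{Constant frequency and the higher regularity of branch sets}, preprint, 2014.
\bibitem{KW} B.~Krummel and N.~Wickramasekera, \emph{Analysis of singularities of area minimizing currents: planar frequency, branch points of rapid decay, and weak locally uniform approximation}, preprint, 2023.
\bibitem{Liu} Z.~Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singular sets}, preprint.
\bibitem{Mor} C.~B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.
\bibitem{Sch} A.~H. Schatz, \emph{An observation concerning Ritz--Galerkin methods with indefinite bilinear forms}, Math. Comp. 28 (1974).
\bibitem{TW} C.~H. Taubes and Y.~Wu, \emph{Examples of singularity models for $\mathbb Z/2$ harmonic 1-forms and spinors in dimension three}, preprint, 2020.
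\bibitem{Ye} G.~Ye, \emph{Special Lagrangians with cylindrical tangent cones}, arXiv:2604.21114.
\end{thebibliography}
\end{document}
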